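\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Rm}{{\rm Rm}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rr}{r_{|\Rm|}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\renewcommand{\epsilon}{\varepsilon}

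\begin{document}
\title{Sharp cone splitting and the singular set of the Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove endpoint regularity estimates for noncollapsed Ricci flows in every dimension, with no curvature assumption. Suppose that the pointed Nash entropy is bounded below at one point. Then, in a unit parabolic ball about that point, the set where the regularity scale is less than $r$ has spacetime volume at most $Cr^4$, and $(|\Rm|-2R)_+$ is bounded in $L^2$. Both exponents are optimal. For limits of such flows we show that every stratum of the singular set is parabolically rectifiable and that the backward tangent flow is unique at almost every singular point. In particular this proves a conjecture of Fang and Li.

The main tool is a cone splitting estimate that is linear in the drop of the pointed entropy, so that it can be summed over scales. It rests on the Poincar\'e inequality of Hein and Naber, which we use to compare conjugate heat kernels with different base points outside a set whose measure is of the order of the entropy drop.
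\end{abstract}
\maketitle

\section{Introduction}

Our subject is the set on which a Ricci flow
\begin{equation}\label{e:RF}
(M^n,g(t)),\quad t\in I,
\end{equation}
has large curvature. Here $M$ is closed and connected, $n\geq 3$, and $I$ is a compact interval. The letters $x,y,z$ denote points of spacetime, and $t_x$ is the time of $x$. With $\tau_x\equiv t_x-t$, the conjugate heat kernel based at $x$ and its measures are written
\[
H_x=(4\pi\tau_x)^{-\frac n2}e^{-f_x},\qquad d\nu_{x;t}=H_x\,d\vol_{g(t)},\qquad \nu_x^\tau\equiv\nu_{x;t_x-\tau}.
\]

\begin{definition}[Hein--Naber \cite{HN}]
The pointed entropy $\cW_x(\tau)$ is the value of Perelman's $\cW$-functional on $H_x$ at time $t_x-\tau$. The pointed Nash entropy is
\[
\cN_x(\tau)\equiv\frac1\tau\int_0^\tau\cW_x=\int f_x\,d\nu_x^\tau-\frac n2 .
\]
The regularity scale $\rr(x)$ is the supremum of all $r$ such that $|\Rm|\leq r^{-2}$ on the $g(t_x)$-ball of radius $r$ about $x$ for all times in $(t_x-r^2,t_x]$.
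\end{definition}

Both entropies are nonpositive and nonincreasing in $\tau$. Following \cite{B1,FL1}, we measure spacetime distances using the $1$-Wasserstein distance $W_1$ of the time slices:
\[
d(x,y)\equiv\inf\left\{r>|t_x-t_y|^{\frac12}:\ W_1(\nu_{x;t},\nu_{y;t})\leq r\ \text{ at }\ t=\max\{t_x,t_y\}-r^2\right\}.
\]
The balls $B_r(x)$ of this metric agree with Bamler's $P^*$-parabolic balls up to a factor of $2$ in the radius. We write $N(S,r)$ for the number of such balls of radius $r$ needed to cover a set $S$.

\subsection{The size of the singular set}
The $\epsilon$-regularity theorem of \cite{HN} bounds $\rr(x)$ from below when the entropy at $x$ is close to zero. It was a first step towards a partial regularity theory like the one for Einstein manifolds \cite{CN}. Bamler \cite{B1,B2,B3} built such a theory under the sole assumption
\begin{equation}\label{e:nc}
t_{x_0}-16\in I,\qquad \cN_{x_0}(16)\geq -Y .
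\end{equation}
He proved that $\{\rr<r\}$ has volume $O(r^{4-\epsilon})$, so that $\Rm\in L^{2-\epsilon}$, for every $\epsilon>0$. In the elliptic setting, the removal of such losses and the rectifiability of the singular set are theorems of Jiang--Naber \cite{JN} and Cheeger--Jiang--Naber \cite{CJN}. We prove their counterparts for the Ricci flow.

\begin{theorem}\label{t:volume}
Under \eqref{e:nc} there is a $C=C(n,Y)$ such that, for all $r\in(0,1]$, the set $S_r\equiv\{x\in B_1(x_0):\rr(x)<r\}$ satisfies
\begin{equation}
N(S_r,r)\leq Cr^{2-n},\qquad \iint_{S_r}d\vol\,dt\leq Cr^4 .
\end{equation}
\end{theorem}

Thus $\Rm$ is bounded in weak $L^2$. It need not be bounded in $L^2$, since $\iint|\Rm|^2$ diverges logarithmically on a shrinking $S^2\times T^{n-2}$. The scalar curvature accounts for all of this divergence.

\begin{theorem}\label{t:L2}
Under \eqref{e:nc} there is a $C=C(n,Y)$ such that
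\begin{equation}
\iint_{B_1(x_0)}(|\Rm|-2R)_+^2\,d\vol\,dt\leq C .
\end{equation}
In particular, $\iint_{B_1(x_0)}|\Rm|^2\leq 2C+8\iint_{B_1(x_0)}R^2$.
\end{theorem}

\begin{remark}
Products of flat tori with Ricci-flat Kummer surfaces near their orbifold limit show that neither the exponent $4$ in Theorem \ref{t:volume} nor the exponent $2$ in Theorem \ref{t:L2} can be increased. For closed Einstein manifolds Theorem \ref{t:L2} gives the $L^2$ estimate of \cite{JN}, which is not used in our proof.
\end{remark}

In dimension four, Theorem \ref{t:volume} is due to Fang--Li \cite{FL2}; see also Fluck \cite{Fl} for K\"ahler surfaces. In higher dimensions, endpoint curvature estimates on time slices have been obtained under curvature assumptions: in $L^1$ for Type I flows \cite{GL}, and in $L^2$ for flows with bounded scalar curvature and $n\leq7$ \cite{HZ}.

\subsection{Rectifiability and uniqueness of tangent flows}
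Consider a sequence of flows satisfying \eqref{e:nc} with $t_{x_0}=0$. After passing to a subsequence, the balls $(B_1(x_0),d)$ converge in the Gromov--Hausdorff sense to a compact metric space $Z$ with a time function. Each $z\in Z$ has tangent flows, and these are possibly singular shrinking solitons \cite{B3,FL1}. We only consider tangent flows at negative times. As in \cite{B3}, a soliton is called \emph{$k$-symmetric} if it splits off $\R^k$, or if it is a static cone that splits off $\R^{\max\{k-2,0\}}$. The singular set $\cS\subset Z$ is stratified by
\[
\cS^k\equiv\{z:\text{no tangent flow at $z$ is $(k+1)$-symmetric}\},\qquad \cS^0\subset\dots\subset\cS^{n-2}=\cS .
\]
Theorem \ref{t:volume} gives $N(\cS,r)\leq Cr^{2-n}$, and hence $\cH^{n-2}(\cS)\leq C(n,Y)$.

\begin{theorem}\label{t:rect}
Let $0\leq k\leq n-2$.

{\rm (1)} Up to an $\cH^k$-null set, $\cS^k$ is covered by countably many compact sets, each of which has either a bi-Lipschitz embedding into $\R^k$ or a time-preserving bi-Lipschitz embedding into parabolic $\R^{k-2}\times\R$. For the set of points all of whose tangent flows are static, only embeddings of the second kind are needed.

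{\rm (2)} At $\cH^k$-almost every point of $\cS^k$, every tangent flow is $k$-symmetric.

{\rm (3)} At $\cH^{n-2}$-almost every point of $\cS$ the tangent flow is unique, and it is one of
\begin{equation}\label{e:models}
\R^{n-2}\times S^2,\qquad \R^{n-2}\times\R P^2,\qquad \R^{n-4}\times(\R^4/\Gamma),
\end{equation}
where $\Gamma\subset O(4)$ is a nontrivial finite group acting freely on $S^3$.
\end{theorem}

Fang and Li proved rectifiability and almost everywhere uniqueness for $n=4$. In general dimension they proved rectifiability of the sets of cylindrical and generalized cylindrical singularities \cite{FL2,FL3}. The case of the flat cones in \eqref{e:models} is \cite[Conjecture 1.4]{FL2}, which follows from (1) and (3). For $k<n-2$ we do not claim a uniform bound on the $\cH^k$-measure of the quantitative strata.

\subsection{Sharp cone splitting}
A function is \emph{caloric} if it solves $\Box u\equiv(\partial_t-\Delta)u=0$ from some time on. For caloric functions put
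\[
\langle u,v\rangle_{x,r}\equiv\int\langle\nabla u,\nabla v\rangle\,d\nu_x^{r^2}.
\]
The associated seminorm $\|u\|_{x,r}$ is nondecreasing in $r$, and it is constant exactly when $\nabla u$ is parallel.

\begin{definition}
For $r>s$ define
\[
\sigma_m(x;r,s)\equiv\inf_{\cU}\sup_{u\in\cU\setminus0}\Big(1-\frac{\|u\|_{x,s}^2}{\|u\|_{x,r}^2}\Big),\qquad
\kappa(x;r,s)\equiv r^2\int_{s^2}^{r^2}\!\!\int|\Ric|^2\,d\nu_x^\tau\,d\tau .
\]
Here $\cU$ runs over the $m$-dimensional spaces of caloric functions on $\{t\geq t_x-r^2\}$ modulo constants, and $\sigma_m\equiv0$ for $m\leq0$. We call $x$ \emph{$(k,\epsilon,r)$-symmetric} if
\[
\sigma_k(x;r,\tfrac r2)\leq\epsilon\qquad\text{or}\qquad(\sigma_{k-2}+\kappa)(x;r,\tfrac r2)\leq\epsilon .
\]
\end{definition}

For fixed $k$ we treat the two alternatives in parallel, using the following notation.
\[
\begin{array}{llll}
\text{Horizontal type:}& m\equiv k, & D(x,r)\equiv\sigma_m(x;r,\frac r4), & Q\equiv\bar B_1^m .\\[2pt]
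\text{Vertical type:}& m\equiv k-2, & D(x,r)\equiv(\sigma_m+\kappa)(x;r,\frac r4), & Q\equiv\bar B_1^m\times[-1,1].
\end{array}
\]

\begin{definition}\label{d:chart}
A \emph{$\theta$-chart} at $(x,r)$ is an $m$-tuple $U$ of caloric functions, orthonormal for $\langle\cdot,\cdot\rangle_{x,r}$, such that $\|u\|_{x,r/\theta}\leq(1+\theta^2)\|u\|_{x,r}$ on its span. The \emph{coordinates} of a point $y$ are $(U(y)-U(x))/r$, together with $(t_y-t_x)/r^2$ in the vertical case. Given a chart and a constant $\Lambda$, a set $F$ is \emph{$\theta$-dense} at $(x,r)$ if every point of $Q$ is within Euclidean distance $\theta$ of the coordinates of a point of $F\cap B_{\Lambda r}(x)$.
\end{definition}

\begin{theorem}\label{t:sharp}
Given $\epsilon,\Lambda>0$ and $\rho\leq\rho(n,Y,\epsilon,\Lambda)$, there is a $C=C(n,Y,\epsilon,\Lambda,\rho)$ with the following property. Let $t_x-40\in I$ and
\[
F\equiv\{y\in B_1(x):\ \cW_y(17)\geq-Y,\ \ \cW_y(\tfrac1{64})-\cW_y(17)\leq\delta\}.
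\]
Suppose that $x\in F$, that $x$ is not $(k+1,\epsilon,1)$-symmetric, and that $F$ is $\frac1{100}$-dense at $(x,\rho)$ in some $\frac\rho4$-chart. If $\delta+D(x,1)+D(x,4)\leq C^{-1}$, then
\begin{equation}\label{e:sharp}
D(x,1)\leq C\delta+\tfrac12D(x,4).
\end{equation}
\end{theorem}

What matters is the first power of $\delta$, because entropy drops are summable over scales and their square roots need not be. The elliptic model is the sharp cone splitting theorem of \cite{CJN}, and Gianniotis \cite{G} proved a version for Type I flows. For general flows, the estimate in \cite{FL2} has $\delta^{1/2}$ on the right, and is summed near cylinders by a {\L}ojasiewicz inequality.

The obstacle is that the entropy drop at $y$ controls an integral against $H_y$, whereas we need an integral against $H_x$. Without curvature bounds there is no pointwise comparison of these kernels. We show that, outside a set whose measure is no larger than the error allowed in \eqref{e:sharp}, $H_x$ is dominated at each point by the kernels $H_y$ for all $y$ in a half-space of a finite net. The half-space varies from point to point, but it always contains enough directions.

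The rest of the argument runs as follows. In Section \ref{s:packing} we map a set of points with almost constant entropy into $\R^k$ or $\R^{k-2}\times\R$ by a single chart. Theorem \ref{t:sharp} and a John--Nirenberg argument on the target show that the logarithm of the distortion is exponentially integrable, which gives a packing estimate. In Section \ref{s:proofs} we deduce the main theorems. The plan of combining sharp splitting, a transformation estimate, a gain on balls with too few symmetries, and induction on a monotone quantity comes from \cite{NV,JN,CJN}.

\section{Background material}

By \cite[Corollary 5.11]{B1} and the inequalities
\begin{equation}\label{e:NW}
2\cN_x(2\tau)-\cN_x(\tau)\leq\cW_x(\tau)\leq\cN_x(\tau),
\end{equation}
assumption \eqref{e:nc} gives $\cW_x(1)\geq-C(n,Y)$ on $B_1(x_0)$. We will only work at small scales in this ball, and we rescale freely. After renaming $Y$, we therefore adopt the convention that \emph{$t_x-2\tau\in I$ and $\cW_x(\tau)\geq-Y$ for the base points $x$ and scales $\tau$ under consideration}. In particular $R\geq-\frac n{2\tau}$ at time $t_x-\tau$. Constants $C,c>0$ may depend on $n$ and $Y$.

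\subsection{Heat kernel estimates}
We have $\frac d{dt}\int u\,d\nu_{x;t}=\int\Box u\,d\nu_{x;t}$ for all $u$, and $\nu_{x;s}=\int\nu_{z;s}\,d\nu_{x;t}(z)$ for $s<t$. By the Bochner formula, if $u$ is caloric then $|\nabla u|$ is a subsolution of the heat equation, and
\begin{align}
\|u\|_{x,r}^2-\|u\|_{x,s}^2&=2\int_{s^2}^{r^2}\!\!\int|\nabla^2u|^2\,d\nu_x^\tau\,d\tau,\label{e:energy}\\
\Var_x^\tau(u)\equiv\int(u-u(x))^2\,d\nu_x^\tau&=2\int_0^\tau\|u\|_{x,\sqrt s}^2\,ds .\label{e:var}
\end{align}
In particular $\Var_x^\tau(u)/\tau$ is nondecreasing. Put
\[
T_x\equiv\Ric+\nabla^2f_x-\frac g{2\tau_x},\qquad w_x\equiv\tau_x(2\Delta f_x-|\nabla f_x|^2+R)+f_x-n .
\]

\begin{proposition}[\cite{P,HN,B1}]\label{p:facts}
Write $\nu=\nu_x^\tau$.
\begin{enumerate}
\item $\cW_x'(\tau)=-2\tau\int|T_x|^2d\nu$, $\ w_x\leq0$, $\ \int R\,d\nu\leq\frac n{2\tau}$, $\ f_x\geq-C$, and $\int f_x^2\,d\nu\leq C$.
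\item $\|\phi-\int\phi\,d\nu\|_{L^p(\nu)}\leq C_p\sqrt\tau\,\|\nabla\phi\|_{L^p(\nu)}$ for $1\leq p<\infty$, with $C_2=\sqrt2$.
\item If $u$ is caloric or a nonnegative subsolution, $1<p\leq q$, and $\frac\tau{\tau'}\geq\frac{q-1}{p-1}$, then $\|u\|_{L^q(\nu_x^{\tau'})}\leq\|u\|_{L^p(\nu)}$.
\item $\iint d_{g(t_x-\tau)}^2\,d\nu\,d\nu\leq C(n)\tau$, and $\int e^{\lambda\phi}d\nu\leq e^{\lambda^2\tau}$ if $\phi$ is $1$-Lipschitz with mean zero. Moreover, $W_1(\nu_{x;t},\nu_{y;t})$ is nondecreasing in $t$.
\item $N(B_r(x),\lambda r)\leq C\lambda^{-n-2}$ for $\lambda\leq1$, and $B_r(x)$ has spacetime volume at most $Cr^{n+2}$.
\item If $\cN_x(r^2)\geq-\epsilon_n$, then $\rr(x)\geq\epsilon_nr$, where $\epsilon_n>0$ is dimensional.
\end{enumerate}
\end{proposition}

We refer to (2) as the Poincar\'e inequality and to (3) as hypercontractivity. Since $\Box R=2|\Ric|^2$, the two bounds on $R$ give the following estimate, which needs no entropy bound at $x$:
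\begin{equation}\label{e:ric}
\int_\tau^{\tau'}\!\!\int|\Ric|^2\,d\nu_x^s\,ds\leq\frac n{2\tau}.
\end{equation}

\begin{lemma}\label{l:base}
There is an $A=A(n)\geq1$ such that if $d(x,y)\leq r$, $\tau\geq Ar^2$, and $u$ is caloric, then
\begin{gather}
\|H_y/H_x-1\|_{L^8(\nu_x^\tau)}\leq Ar/\sqrt\tau,\label{e:ratio}\\
\|u\|_{y,r}\leq A\|u\|_{x,Ar},\qquad |u(y)-u(x)|\leq Ar\|u\|_{x,Ar}.\label{e:lip}
\end{gather}
\end{lemma}

\begin{proof}
Let $t=t_x-4r^2$ and $s=t_x-A'r^2$. For $p,q$ in the $t$-slice, Wang's Harnack inequality on a Ricci flow \cite[Theorem 1.3]{KS} states that
\[
u(q)^2\leq\exp\Big(\frac{d_{g(t)}(p,q)^2}{2(t-s)}\Big)\int u^2\,d\nu_{p;s}.
\]
By Proposition \ref{p:facts}(4), the exponential has integral at most $4$ against $\nu_{x;t}\otimes\nu_{y;t}$ if $A'=A'(n)$ is large. Taking square roots, integrating, and using Cauchy--Schwarz, we get $|u(y)|\leq2\|u\|_{L^2(\nu_{x;s})}$. Hence
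\[
|u(y)-u(x)|^2\leq4\Var_x^{A'r^2}(u),
\]
which gives the second half of \eqref{e:lip}. For $\tau\geq7A'r^2$ the right side is at most $Cr^2\tau^{-1}\Var_x^{\tau/7}(u)\leq Cr^2\tau^{-1}\|u\|^2_{L^{8/7}(\nu_x^\tau)}$, and \eqref{e:ratio} follows by duality. Finally,
\[
\|u\|_{y,r}^2\leq\int|\nabla u|^2d\nu_{y;s}\leq2\|\nabla u\|^2_{L^4(\nu_{x;s})}\leq2\|u\|^2_{x,\sqrt{3A'}r}.\qedhere
\]
\end{proof}

We fix $\rho_0\equiv(10A)^{-2}$ from now on.

\subsection{Soliton limits}
Call $x$ \emph{$\eta$-pinched at scale $r$} if $\cW_x(\eta r^2)-\cW_x(r^2/\eta)\leq\eta$. We use the following part of Bamler's theory.

\begin{theorem}[\cite{B2,B3}]\label{t:bamler}
Let $x_i$ be points at time $0$ in a sequence of flows, $\eta_i$-pinched at scale $1$ with $\eta_i\to0$. Then a subsequence $\mathbb F$-converges to a metric soliton $\cX$ over $(-\infty,0)$, which is invariant under parabolic rescaling. Each time slice is the completion of its connected regular part, and its singular set has codimension at least $4$. On the regular part the flows and the kernels $H_{x_i}$ converge smoothly. The limit kernel is positive and has unit mass there, its potential solves the shrinking soliton equation, and the Nash entropies converge.

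If $\cX$ is Ricci-flat, then it is a static cone. If there are caloric functions $u_1^i,\dots,u_m^i$ with $\iint|\langle\nabla u_a^i,\nabla u_b^i\rangle-\delta_{ab}|\,d\nu_{x_i;t}\,dt\to0$ over every compact interval in $(-\infty,0)$, then $\cX$ splits off $\R^m$.
\end{theorem}

\begin{lemma}\label{l:limits}
In this situation the following hold.
\begin{enumerate}
\item If $\kappa(x_i;1,\frac12)\to0$, then $\cX$ is a static cone. If $\sigma_m(x_i;1,\frac12)\to0$, then $\cX$ splits off $\R^m$.
\item If $\cX$ is $(n-2)$-symmetric, then it is $\R^n$ or one of the models \eqref{e:models}. If it is $(n-1)$-symmetric, then it is $\R^n$. If it is $\R^n$, then $\rr(x_i)\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first claim follows from smooth convergence and scale invariance. For the second, let $u$ be a unit vector in a space realizing $\sigma_m$. At some $\tau\in[\frac14,\frac13]$, both $\nabla^2u$ and $T_{x_i}$ are $o(1)$ in $L^2(\nu)$, where $\nu=\nu_{x_i}^\tau$. Also $\|\nabla u\|_{L^4(\nu)}\leq1$. With $\Delta_f=\Delta-\nabla f\cdot\nabla$, the weighted Bochner formula gives
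\[
\int(\Delta_fu)^2d\nu=\int\Big(|\nabla^2u|^2+\frac{|\nabla u|^2}{2\tau}+T_{x_i}(\nabla u,\nabla u)\Big)d\nu=\frac1{2\tau}+o(1).
\]
Since $(\int|\nabla u|^2d\nu)^2\leq\Var^\tau_{x_i}(u)\int(\Delta_fu)^2d\nu$, we get $\Var^\tau_{x_i}(u)\geq2\tau-o(1)$. By \eqref{e:var}, $\|u\|_{x_i,r}\to1$ for all $r\in(0,1]$. By \eqref{e:energy} and the $L^1$ Poincar\'e inequality, the splitting hypothesis of Theorem \ref{t:bamler} holds on compact subintervals of $(-1,0)$. After blowing up by factors that tend to infinity slowly enough, it holds on all compact intervals, and the limit is still $\cX$.

(2) If $\cX$ splits off $\R^{n-3}$, it is smooth by the codimension bound. A smooth cone is Euclidean, and the shrinkers of dimension at most two are $\R,\R^2,S^2,\R P^2$. If $\cX$ is a static cone that splits off $\R^{n-4}$, the link of the other factor is a smooth Einstein $3$-manifold, hence is $S^3/\Gamma$. The last claim follows from Proposition \ref{p:facts}(6).
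\end{proof}

\section{Cone splitting}

In this section we fix $x$ with $t_x=0$ and write $\nu^\tau=\nu_x^\tau$.

\subsection{Caloric soliton potentials}
For $y$ with $|t_y|\leq1$, define $h_y$ by
\[
\Box h_y=-\frac n2\ \text{ for }t\geq-16,\qquad h_y=\tau_y(f_y-\cN_y(\tau_y))\ \text{ at }t=-16,
\]
and put
\[
e_y\equiv\tau_y(f_y-\cN_y(\tau_y))-h_y,\qquad \cT_y\equiv\tau_y\Ric+\nabla^2h_y-\tfrac12g=\tau_yT_y-\nabla^2e_y .
\]
Such regularized potentials, and estimates of the following kind, appear in \cite{HJ,FL2}.

\begin{lemma}\label{l:potential}
For $-16\leq t<t_y$ we have $\int e_y\,d\nu_{y;t}=0$ and
\[
\int|\nabla e_y|^2d\nu_{y;t}+2\int_{-16}^t\int|\cT_y|^2d\nu_{y;s}\,ds\leq17\big(\cW_y(t_y-t)-\cW_y(17)\big).
\]
\end{lemma}

\begin{proof}
We drop the subscript $y$. The conjugate heat equation gives $\Box(\tau f)=-w-\frac n2$. Hence $\Box e=\cW-w$, which has mean zero. The Bianchi identity gives $\nabla w=2\tau\Div_fT$, where $\Div_fT=\Div T-T(\nabla f)$. Therefore
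\[
\frac d{dt}\int|\nabla e|^2d\nu=\int\big(-2|\nabla^2e|^2+4\tau\langle T,\nabla^2e\rangle\big)d\nu=2\int\big(\tau^2|T|^2-|\cT|^2\big)d\nu .
\]
Now integrate from $t=-16$, where $e=0$.
\end{proof}

\begin{lemma}
For all Lipschitz $\phi$ and smooth $u$, with norms in $L^2(\nu^\tau)$,
\begin{gather}
\|\phi\nabla f_x\|\leq4\|\nabla\phi\|+C\tau^{-\frac12}\|\phi\|,\label{e:hardy}\\
\Big|\int\langle\Ric,\nabla^2u\rangle\,d\nu^\tau\Big|\leq C\|T_x\|\big(\|\nabla^2u\|+\tau^{-\frac12}\|\nabla u\|\big).\label{e:orth}
\end{gather}
\end{lemma}

\begin{proof}
The bounds $w\leq0$, $f\geq-C$ and $R\geq-\frac n{2\tau}$ give $\Delta f\leq\frac12|\nabla f|^2+C/\tau$. Inserting this into $\int\phi^2|\nabla f|^2d\nu=\int(\phi^2\Delta f+2\phi\langle\nabla\phi,\nabla f\rangle)d\nu$ proves \eqref{e:hardy}. Next, $\Div_f\Ric=\nabla\tr T-\Div T$, so two integrations by parts give
\[
\int\langle\Ric,\nabla^2u\rangle\,d\nu=\int\big(\tr T\,\Delta_fu-\langle T,\nabla^2u\rangle+T(\nabla f,\nabla u)\big)d\nu .
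\]
Apply \eqref{e:hardy} with $\phi=|\nabla u|$.
\end{proof}

For $y\in B_{\rho_0}(x)$ put
\[
a_y\equiv t_x-t_y,\qquad u_y\equiv h_x-h_y,\qquad Z_y\equiv\cT_x-\cT_y=a_y\Ric+\nabla^2u_y .
\]
The function $u_y$ is caloric. At $t=-16$ it equals $\tau_y\log(H_y/H_x)+a_yf_x$ plus a bounded constant. Let $\phi=H_y/H_x-1$ and $\phi'=H_x/H_y-1$. Then $|\log(1+\phi)-\phi|\leq|\phi\phi'|$, and by \eqref{e:ratio} and H\"older's inequality both $\phi$ and $\phi'$ are $O(d(x,y))$ in $L^4(\nu^{16})$. Thus
\begin{equation}\label{e:linear}
\|u_y-u_y(x)-16(H_y/H_x-1)\|_{L^2(\nu^{16})}\leq Cd(x,y)^2,\qquad|u_y(x)|\leq C .
\end{equation}
By \eqref{e:var} it follows that
\begin{equation}\label{e:usize}
\|u_y\|_{x,3}^2\leq\Var_x^{16}(u_y)\leq Cd(x,y)^2 .
\end{equation}

\subsection{Mixed norms}
Changing the base point from $y$ to $x$ lowers the integrability of $\cT_y$ below $L^2$, while $\Ric$ and $\nabla^2u$ are only known to lie in $L^2$. We recover a duality by conditioning on an intermediate time. Let $\nu_*\equiv\nu^{1/32}$. For a tensor $S$ and a point $z$ at time $-\frac1{32}$, put
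\[
[S]_b(z)\equiv\Big(\int_{-b}^{-1/16}\!\!\int|S|^2d\nu_{z;t}\,dt\Big)^{\frac12},\qquad\|S\|_{(p,b)}\equiv\|[S]_b\|_{L^p(\nu_*)} .
\]
Then $\|S\|_{(2,b)}$ is the $L^2(d\nu_{x;t}\,dt)$ norm over $[-b,-\frac1{16}]$. Its inner product is bounded by $\|S\|_{(3/2,b)}\|S'\|_{(3,b)}$. By \eqref{e:ric}, \eqref{e:energy} and Jensen's inequality, for $b\leq16$ and caloric $u$,
\begin{equation}\label{e:mixed}
[\Ric]_b\leq C,\qquad[\nabla^2u]_b^2(z)\leq\int|\nabla u|^2d\nu_{z;-b},\qquad\|\nabla^2u\|_{(3,b)}\leq\|\nabla u\|_{L^3(\nu^b)} .
\end{equation}

\begin{lemma}\label{l:weak}
Let $(a,u,Z)=\sum c_i(a_{y_i},u_{y_i},Z_{y_i})$, where $y_i\in B_{\rho_0}(x)$. Suppose that $\cW(\frac1{64})-\cW(17)\leq\delta$ at $x$ and at each $y_i$. Then, with $C$ depending also on $\sum|c_i|$,
\begin{gather}
\|Z\|_{(3/2,16)}\leq C\sqrt\delta,\qquad|a|\,\kappa(x;1,\tfrac14)\leq C\sqrt\delta,\label{e:weak1}\\
\|\nabla^2u\|_{(2,1)}^2\leq C\sqrt\delta\,\|\nabla u\|_{L^{3/2}(\nu^4)}\leq C\sqrt\delta .\label{e:weak2}
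\end{gather}
\end{lemma}

\begin{proof}
By Lemma \ref{l:potential}, $[\cT_y]_{16}$ has norm at most $C\sqrt\delta$ in $L^2(\nu_{y;-1/32})$ for $y=x,y_i$. By \eqref{e:ratio} the same holds in $L^{3/2}(\nu_*)$, which is the first bound. By \eqref{e:orth} and \eqref{e:energy}, the inner product of $\Ric$ and $\nabla^2u$ over $[-1,-\frac1{16}]$ has size at most $C\sqrt\delta\|u\|_{x,1}$. Pair the identity $Z=a\Ric+\nabla^2u$ first with $\Ric$ and then with $\nabla^2u$. The remaining bounds follow from \eqref{e:mixed}, \eqref{e:usize}, and $\|\nabla u\|_{L^3(\nu^1)}\leq\|\nabla u\|_{L^{3/2}(\nu^4)}$.
\end{proof}

\subsection{Separation of pinched points}
The functions $u_y$ detect distances. This follows from Perelman's monotonicity formula applied to the average of two kernels.

\begin{lemma}\label{l:sep}
There is a $c=c(n,Y)>0$ with the following property. Let $y,y'\in B_{\rho_0}(x)$ be $\eta$-pinched at scale $1$, with $d\equiv d(y,y')\geq\gamma$ and $\eta\leq\eta(n,Y,\gamma)$. If $|t_y-t_{y'}|\leq cd^2$, then $u\equiv u_{y'}-u_y$ satisfies
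\[
u(y')-u(y)\geq cd^2,\qquad\|u\|_{x,1}\geq cd .
\]
\end{lemma}

\begin{proof}
By \eqref{e:lip}, $|u(y')-u(y)|\leq A^2d\|u\|_{x,1}$, so it suffices to prove the first inequality. Rescale so that $d=1$, and write $o(1)$ for terms that tend to zero with $\eta$. Put $a=t_y-t_{y'}$, $\tau=\frac12(\tau_y+\tau_{y'})$, $v=\frac12(H_y+H_{y'})$, and
\[
\mathcal I(\tau)\equiv\frac12\int\Big(H_y\log\frac{H_y}v+H_{y'}\log\frac{H_{y'}}v\Big)d\vol\geq0 .
\]
Let $\tau_0=\tau_0(n)$ be small and $|a|\leq\tau_0$. At $\tau=\tau_0$ the two measures have $W_1$-distance at least $\frac12$ and variance at most $C\tau_0$. Their total variation distance is therefore at least $\frac12$, and Pinsker's inequality gives $\mathcal I(\tau_0)\geq\frac18$. Now
\[
-\int v\log v\,d\vol-\frac n2\log(4\pi e\tau)=\mathcal I(\tau)+\frac{\cN_y(\tau_y)+\cN_{y'}(\tau_{y'})}2+\frac n4\log\Big(1-\frac{a^2}{4\tau^2}\Big).
\]
The product of $\tau$ and the left side is concave, because its derivative is the $\cW$-functional of $v$. On $[\tau_0,4A]$ the two Nash entropies are constant up to $o(1)$. So on this interval the nonnegative function $\tau\mathcal I(\tau)$ is within $O(a^2)+o(1)$ of a concave function. It follows that $2A\,\mathcal I(2A)\geq\tau_0/20$ when $|a|$ and $\eta$ are small.

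At $\tau=2A$, Lemma \ref{l:potential}, the Poincar\'e inequality and \eqref{e:ratio} show that $e_y,e_{y'}$ are $o(1)$, and $h_y,h_{y'}$ are bounded, in $L^1$ of either measure. By convexity of relative entropy,
\[
4\mathcal I(2A)\leq\int(f_y-f_{y'})(H_{y'}-H_y)\,d\vol=\frac{u(y')-u(y)}{2A}+O(|a|)+o(1).\qedhere
\]
\end{proof}

\begin{corollary}\label{c:gain}
Let $k\geq1$ and $\epsilon',\gamma\in(0,1)$, and let $\eta\leq\eta(n,Y,\epsilon',\gamma)$. Suppose that $x$ is $\eta$-pinched at scale $1$ and that $D(x,1)>\epsilon'$ for both types. Then the points of $B_{\rho_0}(x)$ that are $\eta$-pinched at scale $1$ can be covered by $C(n,Y)\gamma^{1-k}$ balls of radius $\gamma$.
\end{corollary}

\begin{proof}
The heat flow is a compact contraction from the norm $\|\cdot\|_{x,1}$ to the norm $\|\cdot\|_{x,1/4}$, and its squared singular values are the numbers $1-\sigma_l(x;1,\frac14)$. Let $\Sigma$ be spanned by the singular vectors with $\sigma_l\leq\epsilon'/2$. By \eqref{e:usize} and \eqref{e:weak2}, the $u_y$ lie within $o(1)$ of a bounded subset of $\Sigma$. By Lemma \ref{l:sep}, a $\gamma$-separated set of pinched points is $c\gamma$-separated for $\|u_y-u_{y'}\|_{x,1}+|t_y-t_{y'}|^{1/2}$.

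If $\kappa(x;1,\frac14)>\epsilon'/2$, then $t_y=o(1)$ by \eqref{e:weak1}, and $\dim\Sigma\leq k-1$. Otherwise $\dim\Sigma\leq k-3$, and time contributes a factor $\gamma^{-2}$. In both cases the separated set has at most $C\gamma^{1-k}$ points.
\end{proof}

\subsection{Proof of Theorem \ref{t:sharp}}
Choose at most $C(n)$ points $y_i\in F\cap B_{\Lambda\rho}(x)$ whose coordinates are $\frac1{50}$-dense in $Q$. We write $u_i,a_i,e_i,H_i,\dots$ for the associated objects. A \emph{combination} is a triple $(a,u,Z)$ as in Lemma \ref{l:weak} with coefficients bounded by $C$, where $u$ may be changed by a constant. Put
\[
\alpha\equiv\delta+D(x,1)+D(x,4),\qquad\beta\equiv\sqrt{\delta\alpha}+\alpha^2\geq\delta .
\]
It suffices to prove $D(x,1)\leq C\beta$, because $C\beta\leq C'\delta+\alpha/4$ for small $\alpha$. Constants denoted $C_0$ depend only on $n,Y,\Lambda$.

\smallskip
(1) \emph{Half-spaces.} Let $U$ be the chart, and put $\xi(u)\equiv\langle u,U\rangle_{x,1}\in\R^m$ and $\xi_i\equiv\xi(u_i)$. By \eqref{e:linear} and the polarization of \eqref{e:var},
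\[
U(y_i)-U(x)=\int(U-U(x))\Big(\frac{H_i}{H_x}-1\Big)d\nu^{16}=\frac18\int_0^{16}\langle u_i,U\rangle_{x,\sqrt\tau}\,d\tau+O(C_0\rho^2).
\]
By \eqref{e:energy} and Cauchy--Schwarz, $|\langle u_i,U\rangle_{x,r}-\xi_i|\leq C_0\rho\|u_i\|_{x,\max\{r,1\}}$ for $r\in[\rho,4]$. With \eqref{e:var} and \eqref{e:usize} this gives $|U(y_i)-U(x)-2\xi_i|\leq C_0\rho^2$.

Let $\zeta_i\equiv\xi_i$ in the horizontal case and $\zeta_i\equiv(\xi_i,a_i)$ in the vertical case. For small $\rho$, a fixed invertible diagonal map takes the $\zeta_i$ to a set that is $\frac1{10}$-dense in $Q$. Given unit vectors $\omega,\omega'$, there is a unit vector $p$ with $p\cdot\omega\geq\frac12$ and $|p\cdot\omega'|\geq\frac12$. Hence, for all vectors $\omega$ and $\omega'$,
\begin{equation}\label{e:half}
|\omega'|^2\leq C\sum_{i:\ \omega\cdot\zeta_i\geq0}(\omega'\cdot\zeta_i)^2 .
\end{equation}

\smallskip
(2) \emph{Linear relations.} Since $\alpha$ is small and $x$ is not $(k+1,\epsilon,1)$-symmetric,
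\begin{equation}\label{e:gap0}
\sigma_{m+1}(x;1,\tfrac12)>\tfrac\epsilon2,\qquad\text{and in the horizontal case }\ \kappa(x;1,\tfrac14)>\tfrac\epsilon2 .
\end{equation}
Apply the first inequality to the span of $U$ and $u$. Since $\rho^2\ll\epsilon$, we obtain
\begin{equation}\label{e:gap}
\xi(u)=0\quad\Longrightarrow\quad\|u\|_{x,1}^2\leq C(\epsilon)\big(\|u\|_{x,1}^2-\|u\|_{x,1/2}^2\big).
\end{equation}
Every combination satisfies $|a|\,\|\Ric\|_{(2,16)}\leq C\sqrt\alpha$. In the vertical case this holds by the definition of $\alpha$. In the horizontal case it holds because $|a|\leq C\sqrt\delta$, by \eqref{e:weak1} and \eqref{e:gap0}. Therefore
\begin{equation}\label{e:hess}
\|\nabla^2u\|_{(3/2,16)}\leq C\sqrt\alpha .
\end{equation}
By \eqref{e:energy}, $\int|\nabla u|^2d\nu_{z;-4}\leq\int|\nabla u|^2d\nu_{z;-1}+2[\nabla^2u]_4^2(z)$. Take square roots and then $L^{3/2}(\nu_*)$ norms. Jensen's inequality gives
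\[
\|\nabla u\|_{L^{3/2}(\nu^4)}\leq\|u\|_{x,1}+C\sqrt\alpha .
\]
If $\xi(u)=0$, then \eqref{e:gap} and \eqref{e:weak2} now give $\|u\|_{x,1}^2\leq C\sqrt\delta(\|u\|_{x,1}+\sqrt\alpha)$, and so $\|u\|_{x,1}^2\leq C\beta$.

By \eqref{e:half} there are combinations $V_1,\dots,V_m$, vanishing at $x$, such that the $\xi(V_l)$ form the standard basis of $\R^m$. We have shown that
\begin{equation}\label{e:relation}
u_i=u_i(x)+\xi_i\cdot V+v_i,\qquad v_i(x)=0,\qquad\|v_i\|_{x,1}^2\leq C\beta .
\end{equation}
Put $\mathbf S\equiv\nabla^2V$ in the horizontal case and $\mathbf S\equiv(\nabla^2V,\Ric)$ in the vertical case. Then
\begin{equation}\label{e:ZS}
\|Z_i-\zeta_i\cdot\mathbf S\|_{(2,1)}^2\leq C\beta .
\end{equation}
The Gram matrix of $V$ at scale $1$ is at least $\frac12$, so $D(x,1)\leq C\|\mathbf S\|_{(2,1)}^2$. It remains to bound this norm.

\smallskip
(3) \emph{Gradient tails.} By \eqref{e:hess} there is a $\tau\in[6,9]$ with $\|\nabla^2u_i\|_{L^{3/2}(\nu^\tau)}\leq C\sqrt\alpha$. At this time the mean of $|\nabla u_i|$ is at most $C_0\rho$, by \eqref{e:usize}. Apply the $L^{3/2}$ Poincar\'e inequality to $|\nabla u_i|$, and then hypercontractivity to the subsolution $q_i\equiv(|\nabla u_i|-C_0\rho)_+$. This gives
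\begin{equation}\label{e:tail}
\|q_i\|_{L^4(\nu^\tau)}\leq C\sqrt\alpha\qquad\text{for all }\tau\leq1 .
\end{equation}

\smallskip
(4) \emph{Comparison of kernels.} In this step we work at time $-\frac1{32}$, and $\|\cdot\|$ is the $L^2(\nu_*)$ norm. Define
\[
\ell_i\equiv\log\frac{H_i}{H_x}+\frac{e_i}{\tau_i},\qquad\psi_i\equiv\min\{1,(e_i)_+\}\cdot\min\{1,e^{\ell_i/2}\}.
\]
Up to a bounded constant, $\ell_i$ equals $f_x-h_i/\tau_i$. Consequently
\begin{equation}\label{e:ell}
\tau_i\ell_i=u_i-\frac{a_i}{\tau_x}h_x+\frac{\tau_i}{\tau_x}e_x+O(1),\qquad\tau_i\nabla\ell_i=\nabla u_i+\nabla e_x-a_i\nabla f_x .
\end{equation}
We have
\[
|\nabla\psi_i|\leq1_{\{e_i<1\}}\,e^{\ell_i/2}|\nabla e_i|+\psi_i|\nabla\ell_i| .
\]
On $\{e_i<1\}$ we have $e^{\ell_i}H_x=e^{e_i/\tau_i}H_i\leq C_0H_i$. So the square of the first term is integrated against the correct kernel, and Lemma \ref{l:potential} bounds its integral by $C\delta$. For the second term use \eqref{e:ell}. We apply \eqref{e:tail} to $\nabla u_i$, Lemma \ref{l:potential} to $\nabla e_x$, and \eqref{e:hardy} to $a_i\nabla f_x$. Since $0\leq\psi_i\leq1$, the result is
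\[
\|\nabla\psi_i\|^2\leq C\delta+C\alpha\|\psi_i\|+C_0\rho^2\big(\|\psi_i\|^2+\|\nabla\psi_i\|^2\big).
\]
Moreover $\int\psi_i\,d\nu_*\leq C\|e_i\|_{L^2(\nu_{y_i;-1/32})}\leq C\sqrt\delta$ by \eqref{e:ratio}. The Poincar\'e inequality gives $\|\psi_i\|^2\leq\|\nabla\psi_i\|^2+C\delta$. For small $\rho$ we conclude that
\[
\|\psi_i\|^2\leq C(\delta+\alpha^2)\leq C\beta .
\]

Let $\omega(z)\equiv V(z)$ in the horizontal case and $\omega(z)\equiv(V(z),-h_x(z)/\tau_x)$ in the vertical case. By Chebyshev's inequality, off a set of $\nu_*$-measure $C\beta$ we have $|v_i|\leq1$, $|e_x|\leq1$, and, in the horizontal case, $|a_ih_x|\leq1$. There \eqref{e:relation} and \eqref{e:ell} give $\tau_i\ell_i\geq\omega\cdot\zeta_i-C$. Wherever $\ell_i\geq-C$ and $e_i\geq1$ we have $\psi_i\geq c$, and this also happens only on a set of measure $C\beta$. So there is a set $\mathcal B$ with $\nu_*(\mathcal B)\leq C\beta$ such that
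\begin{equation}\label{e:dom}
z\notin\mathcal B,\quad\omega(z)\cdot\zeta_i\geq0\quad\Longrightarrow\quad H_x(z)\leq CH_i(z).
\end{equation}

\smallskip
(5) \emph{Conclusion.} For $z\notin\mathcal B$, apply \eqref{e:half} with $\omega=\omega(z)$ to each tensor component of $\mathbf S$. By \eqref{e:dom} we get, at $z$,
\[
[\mathbf S]_1^2\leq C\sum_i\Big([Z_i-\zeta_i\cdot\mathbf S]_1^2+[\cT_x]_1^2+\frac{H_i}{H_x}[\cT_i]_1^2\Big).
\]
The $\nu_*$-integral of the right side is at most $C\beta$, by \eqref{e:ZS} and Lemma \ref{l:potential}. On $\mathcal B$ we use \eqref{e:mixed}, the inequality $|\nabla V|^2\leq C+C\sum q_i^4$, and \eqref{e:tail}:
\[
\int_{\mathcal B}[\mathbf S]_1^2\,d\nu_*\leq C\nu_*(\mathcal B)+C\sum_i\int q_i^4\,d\nu^1\leq C\beta .
\]
Hence $\|\mathbf S\|_{(2,1)}^2\leq C\beta$, which proves the theorem. \qed

\section{A packing estimate}\label{s:packing}

Fix $k$ and $\epsilon$, and let $r_j\equiv2^{-j}$. Constants may now depend on $\epsilon$.

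\begin{definition}
A family $F_0\supset F_1\supset\dots\supset F_J$ of subsets of a unit ball, with $F_j\equiv\emptyset$ for $j>J$, is \emph{$\eta$-admissible} if every $x\in F_j$ satisfies
\[
\cW_x(\eta r_j^2)-\cW_x(1/\eta)\leq\eta
\]
and is not $(k+1,\epsilon,r_i)$-symmetric for any integer $i$ with $\eta^{1/4}r_j\leq r_i\leq\eta^{-1/4}$.

Given $\theta>0$ and $x\in F_j$, let $P_j(x)$ be the infimum of all $\delta\leq1$ such that, for one of the two types, the set
\[
\{y\in F_{j+1}:\ D(y,r_j)\leq\theta,\ \ \cW_y(\theta r_j^2)-\cW_y(r_j^2/\theta)\leq\delta\}
\]
is $\theta$-dense at $(x,r_j)$ in some $\theta$-chart. If there is no such $\delta$, put $P_j(x)\equiv1$.
\end{definition}

\begin{theorem}\label{t:packing}
There is a choice of $\Lambda=\Lambda(n,Y,\epsilon)$ in Definition \ref{d:chart} such that the following holds for every small $\theta>0$ and all $\eta\leq\eta(n,Y,\epsilon,\theta)$. If $(F_j)$ is $\eta$-admissible and each $X_j\subset F_j$ is $r_j$-separated, then
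\begin{equation}\label{e:packing}
\sum_j\sum_{x\in X_j}r_j^kP_j(x)\leq C(n,Y,\epsilon,\theta).
\end{equation}
In particular, $N(F_j,r_j)\leq Cr_j^{-k}$.
\end{theorem}

The last claim follows by truncating the family at $j$, which makes $P_j\equiv1$. In the proof we choose $\Lambda$ first, then a dyadic $\rho$ as in Theorem \ref{t:sharp}, and then a large integer $L$ depending also on $\theta$. We put $\epsilon'\equiv2^{-L}$. After that we choose a small dyadic $\gamma$, and finally $\eta\leq\epsilon'$.

\subsection{A chart on the symmetric part}
Fix one of the two types, write $D_i(x)\equiv D(x,r_i)$, and let
\[
G_j\equiv\{x\in F_j:\ D_i(x)\leq\epsilon'\text{ for }-L\leq i\leq j\}.
\]
For $k\leq1$ the vertical sets are empty. If $G_0\neq\emptyset$, pick $x_*\in G_0$ and let $\cU$ realize $\sigma_m(x_*;r_{-L},r_{2-L})$. Put
\[
b_i(x)\equiv\sup_{u\in\cU\setminus0}\Big(1-\frac{\|u\|_{x,r_{i+1}}^2}{\|u\|_{x,r_i}^2}\Big),
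\]
with $b_i\equiv0$ if $m=0$. The next lemma plays the role of the transformation theorems in \cite{CJN,G,FL2}.

\begin{lemma}\label{l:transf}
If $x\in G_j$, then $b_i(x)\leq C\epsilon'$ for $2-L\leq i\leq j$, and
\[
\sum_{i=0}^jb_i(x)\leq C\epsilon'+C\sum_{i=-L}^jD_i(x).
\]
\end{lemma}

\begin{proof}
Let $A_i$ be the heat flow, viewed as a compact contraction from $\|\cdot\|_{x,r_i}$ to $\|\cdot\|_{x,r_{i+1}}$, and let $\Sigma_i$ be spanned by its first $m$ singular vectors. The squared singular values are at least $1-D_i$ on $\Sigma_i$. As in \eqref{e:gap0}, they are at most $1-\frac\epsilon2$ on $\Sigma_i^\perp$, and the same upper bound holds for $A_{i+1}$ on $\Sigma_{i+1}^\perp$.

Let $W$ realize $\sigma_m(x;r_i,r_{i+2})$. Because of these gaps, the largest angle between $W$ and $\Sigma_i$ is at most $C\sqrt{D_i}$, and so is the one between $A_iW$ and $\Sigma_{i+1}$. Hence the angle between $A_i\Sigma_i$ and $\Sigma_{i+1}$ is at most $C\sqrt{D_i}$.

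Let $\phi_i$ be the largest angle between $\cU$ and $\Sigma_i$. Since $A_i\Sigma_i\perp A_i\Sigma_i^\perp$, the map $A_i$ decreases the tangent of this angle by a definite factor. So there is a $\lambda=\lambda(\epsilon)<1$ such that, as long as $\phi_i\leq\frac\pi4$,
\[
\phi_{i+1}\leq\lambda\phi_i+C\sqrt{D_i}.
\]
Also $c\phi_i^2\leq b_i\leq D_i+\phi_i^2$. Both claims follow by iteration once we know that $b_{2-L}(x)\leq C\epsilon'$.

At $x_*$ we can start the iteration at $i=-L$, so $b_i(x_*)\leq C\epsilon'$ for $-L\leq i\leq0$. For general $x$, let $t=t_x-r_i^2$ with $i\in\{2-L,3-L\}$. By \eqref{e:ratio} and hypercontractivity,
\[
\Big|\int|\nabla u|^2\,d(\nu_{x;t}-\nu_{x_*;t})\Big|\leq C2^{-L}\|\nabla u\|_{L^4(\nu_{x_*;t})}^2\leq C\epsilon'\|u\|_{x_*,r_{-L}}^2 .
\]
This gives $b_{2-L}(x)\leq C\epsilon'$.
\end{proof}

In particular, for large $L$, an orthonormal basis of $\cU$ is both a $\theta$-chart and a $\frac\rho4$-chart at $(x,r_j)$ whenever $x\in G_j$.

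Let $\mathbb V\equiv\cU^*$ in the horizontal case and $\mathbb V\equiv\cU^*\times\R$ in the vertical case. Let $\Phi(y)\in\mathbb V$ be the functional $u\mapsto u(y)-u(x_*)$, together with $t_y$ in the vertical case. Let $|\cdot|_{x,j}$ be the norm dual to $\|\cdot\|_{x,r_j}$, extended in the vertical case by $|(\xi,t)|_{x,j}\equiv\max\{|\xi|_{x,j},|t|^{1/2}\}$. This gauge is subadditive, and for $x\in G_j$
\begin{equation}\label{e:gauge}
|\cdot|_{x,j}\leq|\cdot|_{x,j+1}\leq(1+b_j(x))\,|\cdot|_{x,j}.
\end{equation}

\begin{lemma}\label{l:bilip}
Let $x,y\in G_j$ and $d=d(x,y)$.
\begin{enumerate}
\item If $d\leq2r_j$, then $|\cdot|_{x,j}\leq C|\cdot|_{y,j}$ and $|\Phi(x)-\Phi(y)|_{x,j}\leq Cd$.
\item If $d\geq\frac12\rho_0r_j$, then $|\Phi(x)-\Phi(y)|_{x,j}\geq cd$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{e:lip} and Lemma \ref{l:transf}. For (2), choose $i\leq j$ with $\frac12\rho_0r_i\leq d<\rho_0r_i$ and rescale so that $r_i=1$. It suffices to bound the smaller gauge $|\cdot|_{x,i}$. If $|t_x-t_y|\geq cd^2$, then the type is vertical by \eqref{e:weak1} and \eqref{e:gap0}, and we are done.

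Otherwise $u_y(y)-u_y(x)\geq c$ by Lemma \ref{l:sep}. Write $u_y=u'+u''$ with $u'\in\cU$ and $u''\perp\cU$ for $\langle\cdot,\cdot\rangle_{x,1}$. Then $\|u'\|_{x,1}\leq C$. Since $b_i(x)\leq C\epsilon'$, the gap estimate \eqref{e:gap} applies to $u''$, and with \eqref{e:weak2} it gives $\|u''\|_{x,1}^2\leq C(\sqrt\eta+\epsilon')$. By \eqref{e:lip}, $u'(y)-u'(x)\geq c/2$.
\end{proof}

For $x\in G_j$ put
\[
E_j(x,\lambda)\equiv\{p\in\mathbb V:|p-\Phi(x)|_{x,j}<\lambda r_j\},\qquad E_j(x)\equiv E_j(x,1).
\]
These sets decrease in $j$. For $x,y\in G_j$ with $d(x,y)\geq\frac12\rho_0r_j$ we have
\begin{equation}\label{e:meet}
E_j(x,\lambda)\cap E_j(y,\lambda)\neq\emptyset\quad\Longrightarrow\quad d(x,y)\leq C\lambda r_j .
\end{equation}
To see this, apply both parts of Lemma \ref{l:bilip} at the largest level $i\leq j$ with $d(x,y)\leq2r_i$. We fix $\Lambda\geq1$ larger than this constant $C$. By \eqref{e:meet}, \eqref{e:gauge} and Lemma \ref{l:bilip}(1), whenever $E_j(x,\lambda)$ and $E_j(y,\lambda)$ meet, the gauges $|\cdot|_{x,j}$ and $|\cdot|_{y,j}$ agree up to a factor $C(\lambda)$. In particular, for $x\in G_j$ and $y\in G_i$,
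\begin{equation}\label{e:engulf}
i\geq j,\quad E_i(y,\lambda)\cap E_j(x,\lambda)\neq\emptyset\quad\Longrightarrow\quad E_i(y,\lambda)\subset E_j(x,C(\lambda)).
\end{equation}

\subsection{Exponential integrability of the distortion}
Normalize Lebesgue measure $dp$ on $\mathbb V$ by means of $|\cdot|_{x_*,0}$; if $\mathbb V$ is a point, it has unit mass. The open sets $\Omega_j\equiv\bigcup_{x\in G_j}E_j(x)$ decrease in $j$, and $|\Omega_0|\leq C$. For $p\in\Omega_0$ let $J(p)$ be the last index with $p\in\Omega_{J(p)}$. Using countable subcovers, choose measurably a point $x(p)\in G_{J(p)}$ with $p\in E_{J(p)}(x(p))$. Then $p\in E_j(x(p))$ for all $j\leq J(p)$. Put
\[
B(p)\equiv\sum_{i=0}^{J(p)}b_i(x(p)).
\]
If $x\in G_j$ and $p\in E_j(x)$, the level $j$ gauges of $x$ and $x(p)$ are comparable. So \eqref{e:gauge} gives
\begin{equation}\label{e:jac}
|\cdot|_{x,j}\leq Ce^{B(p)}|\cdot|_{x_*,0},\qquad r_j^k\leq Ce^{nB(p)}|E_j(x)| .
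\end{equation}

Given a small $\vartheta\geq\eta$ and $v>0$, let $l=l(\vartheta)$ be large and define
\[
\psi_j(p)\equiv\begin{cases}0&\text{if }J(p)<j,\\ v&\text{if }j\leq J(p)<j+l,\\ \cW_{x(p)}(\vartheta r_j^2)-\cW_{x(p)}(r_j^2/\vartheta)&\text{if }J(p)\geq j+l.\end{cases}
\]
The middle case records a hole in the image of $G_{j+l}$, and the last case records an entropy drop. By admissibility,
\begin{equation}\label{e:sumpsi}
\sum_j\psi_j\leq C(\vartheta)(v+\eta).
\end{equation}

\begin{lemma}\label{l:dich}
Let $x\in G_j$ and $\delta\equiv C(\vartheta)\fint_{E_j(x)}\psi_j$. If $\delta<v$, then the points $y\in G_{j+1}$ with $\cW_y(\vartheta r_j^2)-\cW_y(r_j^2/\vartheta)\leq\delta$ are $\vartheta$-dense at $(x,r_j)$.
\end{lemma}

\begin{proof}
The coordinates at $(x,r_j)$ identify $E_j(x)$ with the interior of $Q$. Cover this by finitely many subsets of diameter at most $\vartheta/2$ and measure at least $c(\vartheta)$. Each of them contains a point $p$ with $\psi_j(p)\leq\delta<v$, so $J(p)\geq j+l$. Then $x(p)\in B_{\Lambda r_j}(x)$ by \eqref{e:meet}, and its coordinates are within $C2^{-l}\leq\vartheta/2$ of $p$.
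\end{proof}

\begin{proposition}\label{p:exp}
$\int_{\Omega_0}e^{(n+1)B}\,dp\leq C$.
\end{proposition}

\begin{proof}
Take $\vartheta=\rho^2/100$ and $v=\epsilon'$, and write $\rho=2^{-l_0}$. For $x\in G_j$ we claim that
\[
D_{j-l_0}(x)\leq C\fint_{E_j(x)}\psi_j+C\big(\cW_x(\vartheta r_j^2)-\cW_x(r_j^2/\vartheta)\big)+\tfrac12D_{j-l_0-2}(x).
\]
If the number $\delta$ of Lemma \ref{l:dich} is at least $\epsilon'$, this is trivial. Otherwise it is Theorem \ref{t:sharp} at scale $r_j/\rho$. Sum over $j$, absorb the last term, and use Lemma \ref{l:transf} and $L\epsilon'\leq1$. This gives
\[
B(p)\leq C+C\Psi(p),\qquad\Psi(p)\equiv\sum_{j=0}^{J(p)}\fint_{E_j(x(p))}\psi_j ,
\]
where $C$ does not depend on $L$.

We estimate $\Psi$ by the usual duality proof of the John--Nirenberg inequality. By \eqref{e:engulf} there is a constant $\lambda$ such that $p\in\Omega_j$ and $p'\in E_j(x(p))$ imply $p\in E_j(x(p'),\lambda)$, and these two sets have comparable volumes. Let $\mathsf M$ be the maximal operator over all the sets $E_j(y,\lambda)$. By \eqref{e:engulf} and the Vitali argument, $\mathsf M$ is of weak type $(1,1)$. Its norm on $L^{q/(q-1)}$ is therefore at most $Cq$ for $q\geq2$. For $\phi\geq0$, Fubini's theorem and \eqref{e:sumpsi} give
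\[
\int_{\Omega_0}\phi\,\Psi\leq C\int_{\Omega_0}\Big(\sum_j\psi_j\Big)\mathsf M\phi\leq C\epsilon'q\,\|\phi\|_{q/(q-1)} .
\]
Thus $\|\Psi\|_q\leq C\epsilon'q$. If $L$ is large we can sum the exponential series.
\end{proof}

Now take $\vartheta=\theta$ and $v=1$. Lemma \ref{l:dich} gives $P_j(x)\leq C(\theta)\fint_{E_j(x)}\psi_j$ for $x\in G_j$. By \eqref{e:meet} and Proposition \ref{p:facts}(5), the sets $E_j(x)$ with $x\in X_j\cap G_j$ have bounded overlap. So \eqref{e:jac}, \eqref{e:sumpsi} and Proposition \ref{p:exp} yield
\begin{equation}\label{e:tree}
\sum_j\sum_{x\in X_j\cap G_j}r_j^kP_j(x)\leq C(\theta)\int_{\Omega_0}e^{nB}\sum_j\psi_j\,dp\leq C(\theta).
\end{equation}

\subsection{Points that lose a symmetry}
Say that $x$ \emph{stops at level $i$} if $i$ is the first index for which $x\in F_i$ but $x$ lies in neither of the two sets $G_i$. For $k=0$ no point stops.

\begin{lemma}\label{l:stop}
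There are points $x_\alpha$, stopping at levels $i_\alpha$, with the following properties.
\begin{enumerate}
\item A point that stops at level $i$ lies in some $B_\alpha\equiv B_{\rho_0r_{i_\alpha}}(x_\alpha)$ with $i_\alpha\leq i$.
\item $\sum_\alpha r_{i_\alpha}^k\leq C$.
\item $N(F_{i_\alpha}\cap B_\alpha,\gamma r_{i_\alpha})\leq C(L)\gamma^{1-k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose stopping points successively, in order of increasing level, each one outside the balls already chosen. This gives (1). At most $C$ of them have $i_\alpha=0$. Each of the others lies in $G_{i_\alpha-1}$ for one of the types. For a fixed type and a small $c$, the sets $E_{i_\alpha-1}(x_\alpha,c)$ are disjoint by \eqref{e:meet}. So (2) follows from \eqref{e:jac} and Proposition \ref{p:exp}.

For (3), observe that we cannot have $D_{i-1}(x)\leq\epsilon'$ for one type and $D_i(x)\leq\epsilon'$ for the other. Indeed, this would give $(\sigma_k+\kappa)(x;r_i,r_{i+1})\leq2\epsilon'$, and $x$ would be $(k+1,\epsilon,r_i)$-symmetric. Hence there is a level $i\in[i_\alpha-L,i_\alpha]$ at which $D_i(x_\alpha)>\epsilon'$ for both types. Apply Corollary \ref{c:gain} at scale $r_i$.
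\end{proof}

\begin{proof}[Proof of Theorem \ref{t:packing}]
Let $\mathcal M$ be the supremum of the left side of \eqref{e:packing} over all $\eta$-admissible families of depth at most $J$. It is finite by Proposition \ref{p:facts}(5). The terms with $x\in G_j$ for one of the types are bounded by \eqref{e:tree}. For every other term we have $x\in B_\alpha$ for some $\alpha$ with $i_\alpha\leq j$.

Fix $\alpha$. The terms with $r_j>\gamma r_{i_\alpha}$ contribute at most $C(\gamma)r_{i_\alpha}^k$. For the remaining terms, restrict the family to each of the balls in Lemma \ref{l:stop}(3) and rescale. The restricted families are admissible, and restriction can only increase $P_j$. So these terms contribute at most $C(L)\gamma^{1-k}(\gamma r_{i_\alpha})^k\mathcal M$. Summing over $\alpha$ gives
\[
\mathcal M\leq C(\theta)+C(\gamma)+C(L)\gamma\mathcal M .
\]
Choose $\gamma$ with $C(L)\gamma\leq\frac12$. The resulting bound does not depend on $J$.
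\end{proof}

\section{Proofs of the main theorems}\label{s:proofs}

\subsection{Curvature near a dense set of singular points}
Let $k=n-2$. By Lemma \ref{l:limits} we can fix $\epsilon=\epsilon(n,Y)$ such that a point that is $\epsilon$-pinched at scale $r$ and $(n-1,\epsilon,r)$-symmetric has $\rr\geq r$. This also fixes $\Lambda$.

\begin{proposition}\label{p:whitney}
There is a $\theta=\theta(n,Y)>0$ such that the following holds for $\eta\leq\theta$. Let $(F_j)$ be $\eta$-admissible, with $\rr\leq\eta r_j$ on each $F_j$. Suppose that $x\in F_j$, $P_j(x)<1$, $d(z,x)<\rho_0r_j$, and $d(z,F_{j+1})\geq\rho_0r_{j+1}$. Then
\begin{equation}\label{e:whitney}
\rr(z)\geq\theta r_j,\qquad(|\Rm|-2R)_+^2(z)\leq\theta^{-1}P_j(x)\,r_j^{-4}.
\end{equation}
\end{proposition}

\begin{proof}
(1) Take a sequence of counterexamples with $\theta\to0$, normalized so that $r_j=1$ and $t_x=0$. We suppress the index and pass to subsequences freely. Choose a number $\delta$, a type, a chart $U$ with $U(x)=0$, and a dense set $\mathcal D\subset F_{j+1}$ as in the definition of $P_j(x)$, such that \eqref{e:whitney} still fails with $\delta$ in place of $P_j(x)$.

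Pick $y_+\in\mathcal D$ with $t_{y_+}\to t_+$, where $t_+=1$ in the vertical case, and take the limit $\cX$ based at $y_+$. Since $\rr(y_+)\to0$, Lemma \ref{l:limits} shows that $\cX$ is one of the models \eqref{e:models}, defined for $t<t_+$. It is one of the two cylinders in the horizontal case and a flat cone in the vertical case.

\smallskip
(2) Let $w$ be $x$, $z$, or a sequence of points of $\mathcal D$, with $t_w\to\bar t$. In the vertical case assume that $\bar t<1$. We identify the limit of $H_w$.

Since $H_w\leq C\tau_w^{-n/2}$, the kernels converge on the regular part of $\cX$, for $t<\min\{\bar t,t_+\}$, to a solution $v\geq0$ of the conjugate heat equation that is bounded on compact time intervals. In the vertical case $v$ lifts to $\R^n$ minus a subspace of codimension $4$, across which it extends smoothly. For very negative $t$, the ratio $H_w/H_{y_+}$ is bounded in $L^2(\nu_{y_+;t})$ by \eqref{e:ratio}, so $v$ has unit mass. Bounded solutions on the models conserve mass. Thus no mass is lost in the limit at any time.

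In the horizontal case $(t_+-t)^{-1}=\int Rv\,d\vol\leq\frac n2(\bar t-t)^{-1}$, and so $\bar t\leq t_+$. The Poincar\'e inequality with constant $2(\bar t-t)$ passes to $v$. It holds first for test functions with compact support in the regular part, and then for all bounded Lipschitz functions, since the singular set has zero capacity. Hence, if $\bar t<t_+$, the trace of $v$ at time $\bar t$ is a Dirac mass, and $v$ is the conjugate heat kernel of a point $\bar w\in\cX$. If $\bar t=t_+$, the same argument shows that the marginal of $v$ on $\R^{n-2}$ is a Euclidean conjugate heat kernel.

If $\bar t<t_+$ and $\bar w$ is a regular point, we call $w$ \emph{regular}. In this case Fatou's lemma gives $\liminf\cN_w(\tau)\geq\cN_{\bar w}(\tau)$, and the right side tends to $0$ with $\tau$. By Proposition \ref{p:facts}(6), $\rr(w)$ is bounded below. The kernels $H_w$ therefore concentrate at $w$ uniformly as $t\to t_w$, and so $w\to\bar w$ under the smooth convergence. In particular, sequences in $\mathcal D$ are never regular.

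At any fixed, very negative time, $U$ converges on the regular part to a tuple with parallel orthonormal gradients. This follows from the chart condition, \eqref{e:energy}, interior estimates, and the bound on $\nabla U$ in $L^4(\nu_{x;t})$. The limit is thus a system of Euclidean coordinates on the factor $\R^m$. Since $U$ is bounded in $L^2(\nu_{w;t})$ and $U(w)=\int U\,d\nu_{w;t}$, the $\R^m$-marginal of $v$ is centered at $\lim U(w)$.

\smallskip
(3) Suppose that $z$ is not regular. By \eqref{e:lip} its coordinates lie in $Q$, so there are points $y\in\mathcal D$ with the same limiting coordinates. By (2), $t_y$ and $t_z$ have the same limit $\bar t$. Moreover, for every $\tau>0$, the measures $\nu_{y;\bar t-\tau}$ and $\nu_{z;\bar t-\tau}$ eventually give mass at least $\frac12$ to a common set of diameter $C\sqrt\tau$. By Proposition \ref{p:facts}(4), $d(y,z)\to0$, contrary to hypothesis. Thus $z$ is regular, and the first inequality in \eqref{e:whitney} eventually holds. In the horizontal case so does the second, because $|\Rm|=R>0$ on $\cX$.

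\smallskip
(4) It remains to estimate $|\Rm|(z)$ in the vertical case. As in \cite{JN}, we read off the curvature from third derivatives of potentials. Choose $y_0,\dots,y_{m+1}\in\mathcal D$ whose coordinates converge to affinely independent points $(\xi_a,t_a)$ with $\frac14\leq t_a\leq\frac34$. Near $\bar z$ the kernels $H_{y_a}$ are bounded below. By Lemma \ref{l:potential} and interior estimates, the potentials $h_a$ converge smoothly there to one quarter of the squared distance from $(\xi_a,0)$. The tensors $\cT_a$ solve the Lichnerowicz heat equation, so Lemma \ref{l:potential} and interior estimates also give
\[
|\nabla\cT_a|(z)+|\nabla^2\cT_a|(z)\leq C\sqrt\delta ,
\]
with $C$ independent of the index of the sequence. Choose bounded $c_a$ with $\sum c_a=0$, $\sum c_at_{y_a}=1$, and $\sum c_a\xi_a=0$. Then $\sum c_a\cT_a=\Ric+\nabla^2u$, where $\nabla u\to0$ smoothly near $\bar z$.

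Write $S\approx0$ if $|S|(z)\leq C\sqrt\delta+o(1)|\Rm|(z)$. Put $(dS)_{ijk}=\nabla_iS_{jk}-\nabla_jS_{ik}$. With a suitable sign convention for $\Rm$, the Ricci and Bianchi identities give, for every function $h$,
\[
(d\nabla^2h)_{ijk}=R_{ijkl}\nabla^lh,\qquad\nabla^i(d\nabla^2h)_{ijk}=R_{ijkl}\nabla^i\nabla^lh+(d\Ric*\nabla h)_{jk}.
\]
Applying these to $\Ric+\nabla^2u$, we get $d\Ric\approx0$ and then $\nabla^i(d\Ric)_{ijk}\approx0$. Applying them to $\cT_a$, we get $R_{ijkl}\nabla^lh_a\approx0$ and $R_{ijkl}\nabla^i\nabla^lh_a\approx0$. Since $\nabla^2h_a\to\frac12g$, the last relation says that $\Ric\approx0$.

Because $\bar z$ is off the singular axis, the limits of the vectors $\nabla h_a(z)$ span a space of dimension $m+1=n-3$. An algebraic curvature tensor that annihilates such a space lives on a three-dimensional space, so it vanishes if its Ricci tensor does. By linear algebra, $\Rm\approx0$. Thus $|\Rm|^2(z)\leq C\delta$, which is a contradiction once $\theta^{-1}$ is large.
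\end{proof}

\subsection{Proof of Theorems \ref{t:volume} and \ref{t:L2}}
Fix $\theta$ as in Proposition \ref{p:whitney}, and then $\eta\leq\min\{\theta,\epsilon^2\}$ as in Theorem \ref{t:packing}. We prove the following statement for every $E$, by downward induction in steps of $\eta$. \emph{There is a $C_E$ such that if $S$ is a Borel subset of a ball of radius $r$ and $\cW_z(r^2/\eta)\geq E$ on $S$, then for all $\lambda>0$,}
\begin{equation}\label{e:induct}
N(S\cap\{\rr<\lambda\},\lambda)\leq C_E\Big(1+\frac r\lambda\Big)^{n-2},\qquad\iint_S(|\Rm|-2R)_+^2\leq C_Er^{n-2}.
\end{equation}
For $E>0$ the set $S$ is empty. The case $E=-Y$ gives both theorems, after covering $B_1(x_0)$ by balls of radius $\sqrt\eta$ and using Proposition \ref{p:facts}(5).

Assume the statement for $E+\eta$, let $C$ depend on $C_{E+\eta}$, and rescale so that $r=1$. Put
\[
F_j\equiv\{z\in S:\ \rr(z)\leq\eta r_j,\ \ \cW_z(\eta r_j^2)\leq E+\eta\}.
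\]
These sets are empty for large $j$ because the flow is smooth. They form an $\eta$-admissible family by the choice of $\epsilon$. A point of $S\setminus F_j$ has either $\rr>\eta r_j$ or $\cW_z(\eta r_j^2)>E+\eta$. Use Proposition \ref{p:facts}(5) for the first kind of point and the inductive hypothesis, on balls of radius $\eta r_j$, for the second. We find:
\begin{itemize}
\item[$(*)$] The part of $S\setminus F_j$ in any ball of radius $4r_j$ satisfies \eqref{e:induct} with $r=r_j$ and constant $C$.
\end{itemize}
This takes care of $S\setminus F_0$. The rest of $S$ is covered by the sets
\[
S_j\equiv\{z\in S:\ d(z,F_j)<\rho_0r_j,\ \ d(z,F_{j+1})\geq\rho_0r_{j+1}\},\qquad j\geq0 .
\]
Choose a maximal $r_j$-separated set $X_j\subset F_j$, at each step picking a point where $P_j$ is at least half of its supremum over the available points. Then every $x\in F_j$ is within $r_j$ of some $x'\in X_j$ with $P_j(x)\leq2P_j(x')$. Assign each $z\in S_j$ to such an $x'$, by way of a point $x\in F_j$ with $d(z,x)<\rho_0r_j$.

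If $P_j(x')\geq\frac12$, we apply $(*)$ at level $j+1$ to the points assigned to $x'$. If $P_j(x')<\frac12$, we apply Proposition \ref{p:whitney} to them. In both cases their contribution to the integral is at most $Cr_j^{n-2}P_j(x')$. Theorem \ref{t:packing} now gives the second estimate in \eqref{e:induct}.

For the first estimate we may assume that $\lambda\leq\theta$. Let $i$ be the first index with $\theta r_i<\lambda$. If $j<i$, then by Proposition \ref{p:whitney} every point of $S_j$ with $\rr<\lambda$ is assigned to an $x'$ with $P_j(x')\geq\frac12$. By $(*)$ and Theorem \ref{t:packing}, all these points are covered by
\[
C\sum_{j<i}\sum_{x'\in X_j}P_j(x')(r_j/\lambda)^{n-2}\leq C\lambda^{2-n}
\]
balls of radius $\lambda$. The sets $S_j$ with $j\geq i$ lie within $r_i$ of $F_i$. Since $N(F_i,r_i)\leq Cr_i^{2-n}$ and $r_i$ is comparable to $\lambda$, they too need only $C\lambda^{2-n}$ balls. This completes the induction. \qed

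\subsection{Proof of Theorem \ref{t:rect}}
For each $z\in Z$ fix approximating points $z_i$. We recall from \cite{B3,FL1} that $\cN_z(\tau)=\lim\cN_{z_i}(\tau)$ exists and is continuous in $z$. The tangent flows at $z$ are the limits, based at $z_{i(l)}$, of the approximating flows viewed at scales $s_l\to0$, where $i(l)\to\infty$ sufficiently fast.

\smallskip
(1) Let $z\in\cS^k$. There is an $\epsilon>0$ such that, for every sufficiently small dyadic $r$, the point $z_i$ is not $(k+1,\epsilon,r)$-symmetric when $i$ is large. Otherwise Lemma \ref{l:limits} would produce a $(k+1)$-symmetric tangent flow. Choose the constants of Section \ref{s:packing} for this $\epsilon$ and any fixed $\theta$, with $C(L)\gamma$ as small as is needed below.

The limit $\lim_{\tau\to0}\cN_z(\tau)$ exists. So by \eqref{e:NW}, $\cS^k$ is a countable union of sets $S$ with the following property, after a dyadic rescaling. For every finite subset of $S$ and every $J$, the approximating points form an admissible family $F_0=\dots=F_J$ when $i$ is large. Theorem \ref{t:packing} gives $\cH^k(\bar S)<\infty$. By exhaustion, it suffices to find a compact bi-Lipschitz piece of positive measure in every compact $K\subset\bar S$ with $\cH^k(K)>0$.

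By the density theorem for Hausdorff content \cite[2.10.19]{Fe}, we can intersect $K$ with a small closed ball and rescale dyadically, so that $K$ lies in a unit ball and $\cH^k_\infty(K)\geq c(k)$. Fix $J$, and approximate $K$ within $\gamma r_J$ by a finite admissible family $F_0=\dots=F_J$. We divide its points into three classes.

First, by Lemma \ref{l:stop}, the points that stop are covered by balls whose radii are at least $\gamma r_J$ and have $k$-th powers summing to at most $C(L)\gamma$. Second, call $x\in G_J$ \emph{bad} if $B>\Theta$ everywhere on $E_J(x)$. By \eqref{e:jac} and Proposition \ref{p:exp}, an $r_J$-separated set of bad points has at most $Ce^{-\Theta}r_J^{-k}$ elements. If $C(L)\gamma$ is small and $\Theta$ is large, these two classes account for at most half of the content of $K$. Hence, for one of the types, there is an $r_J$-separated set $\Gamma_J\subset G_J$ of at least $cr_J^{-k}$ points that are not bad.

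By \eqref{e:jac} and Lemma \ref{l:bilip}, the map $\Phi:\Gamma_J\to(\mathbb V,|\cdot|_{x_*,0})$ is $Ce^\Theta$-bi-Lipschitz. The target is $\R^k$ or parabolic $\R^{k-2}\times\R$, and in the second case $\Phi$ preserves time. Let $J\to\infty$. A subsequence converges to a bi-Lipschitz embedding of a compact set $G\subset K$. The $r_J$-neighborhood of $\Phi(\Gamma_J)$ has Lebesgue measure at least $c$, and hence so does the image of $G$. Thus $\cH^k(G)>0$.

Finally, suppose that all tangent flows at $z\in\cS^k$ are static. Then none of them splits off $\R^k$. By Lemma \ref{l:limits} we may also require that $\sigma_k(z_i;r,\frac r2)>\epsilon$ at all the scales above. The horizontal sets $G_j$ are then empty, and only embeddings of the second kind occur.

\smallskip
(2) We may assume that $k\geq1$. By Egorov's theorem we may also assume that $\cN_z(\tau)$ converges uniformly as $\tau\to0$ on each compact piece $G$. We have $\cH^k(G\cap B)\leq C_Gr^k$ for every ball $B$ of radius $r$. For almost every $z\in G$, the Lebesgue density theorem gives $\cH^k(G\cap B_r(z))\geq c_Gr^k$ for all small $r$. So if $\gamma=\gamma(G)$ is small, $G\cap B_{\rho_0r/2}(z)$ cannot be covered by $C\gamma^{1-k}$ balls of radius $2\gamma r$.

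Apply Corollary \ref{c:gain} to the approximating points of a fine finite subset of $G$. It shows that for every $\epsilon'>0$ and all sufficiently small $r$, the point $z_i$ is $(k,\epsilon',r)$-symmetric when $i$ is large. By Lemma \ref{l:limits}, every tangent flow at $z$ is $k$-symmetric.

\smallskip
(3) By (2) and Lemma \ref{l:limits}, at almost every $z\in\cS$ all tangent flows are among the models \eqref{e:models}. The entropy bound gives $|\Gamma|\leq e^Y$, so only finitely many models can occur up to isometry. If two different ones occurred, there would be dyadic scales $s_l\to0$ such that the blowups at the scales $s_l$ and $2s_l$ have different limits. This is impossible, because each limit is scale invariant. \qed

\begin{thebibliography}{99}
\bibitem{B1} R. Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.
\bibitem{B2} R. Bamler, \emph{Compactness theory of the space of super Ricci flows}, Invent. Math. 233 (2023).
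\bibitem{B3} R. Bamler, \emph{Structure theory of non-collapsed limits of Ricci flows}, arXiv:2009.03243.
\bibitem{CJN} J. Cheeger, W. Jiang, A. Naber, \emph{Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below}, Ann. of Math. 193 (2021).
\bibitem{CN} J. Cheeger, A. Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. 182 (2015).
\bibitem{FL1} H. Fang, Y. Li, \emph{On the structure of noncollapsed Ricci flow limit spaces}, arXiv:2510.12398.
\bibitem{FL2} H. Fang, Y. Li, \emph{Singular sets in noncollapsed Ricci flow limit spaces}, arXiv:2510.26317.
\bibitem{FL3} H. Fang, Y. Li, \emph{Strong uniqueness and rectifiability of generalized cylindrical singularities in Ricci flow}, arXiv:2605.17001.
\bibitem{Fe} H. Federer, \emph{Geometric measure theory}, Springer, 1969.
\bibitem{Fl} H. Fluck, \emph{Diffeomorphism finiteness for non-collapsed solutions to the Ricci flow on K\"ahler surfaces}, arXiv:2611.39141.
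\bibitem{G} P. Gianniotis, \emph{Splitting maps in Type I Ricci flows}, arXiv:2403.20070.
\bibitem{GL} P. Gianniotis, K. Leskas, \emph{$L^1$ curvature bounds for Type I Ricci flows}, preprint, 2025.
\bibitem{HJ} M. Hallgren, W. Jian, \emph{Tangent flows of K\"ahler metric flows}, J. Reine Angew. Math. 805 (2023).
\bibitem{HN} H.-J. Hein, A. Naber, \emph{New logarithmic Sobolev inequalities and an $\epsilon$-regularity theorem for the Ricci flow}, Comm. Pure Appl. Math. 67 (2014).
\bibitem{HZ} X. Huang, W. Zhang, \emph{$L^2$ curvature bounds on Ricci flows with bounded scalar curvature up to dimension 7}, arXiv:2610.10575.
\bibitem{JN} W. Jiang, A. Naber, \emph{$L^2$ curvature bounds on manifolds with bounded Ricci curvature}, Ann. of Math. 193 (2021).
\bibitem{KS} E. Kopfer, K.-T. Sturm, \emph{Functional inequalities for the heat flow on time-dependent metric measure spaces}, J. Lond. Math. Soc. 104 (2021).
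\bibitem{NV} A. Naber, D. Valtorta, \emph{Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps}, Ann. of Math. 185 (2017).
\bibitem{P} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.
\end{thebibliography}
\end{document}
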